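\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{On circular flows with critical circles: sharp linear damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic rates of linear inviscid damping for smooth circular
flows in an annulus, without assuming monotonicity, non-degeneracy or smallness.
Algebraic damping holds if and only if all critical points of the angular
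velocity have finite order and Rayleigh's equation has no growing or neutral
mode. The velocity and its radial component then decay like
$t^{-\min(1,\frac{3}{2m})}$ and $t^{-\min(2,\frac{5}{2m})}$. Here $m$ is the
largest order of a critical point that is degenerate or lies on the boundary,
and $m=1$ if there is none. Both rates are attained, and the vorticity scatters
in $L^2$. The same results hold for shear flows in a channel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the long-time behavior of the 2D Euler equations,
linearized around a circular flow $rU(r)e_\theta$ in an annulus
$0<r_1<r<r_2<\infty$. The angular velocity $U$ is an arbitrary real function in
$C^\infty([r_1,r_2])$. With $\Omega=2U+r\p_rU$, the vorticity $f$ and the
velocity $v=\nabla^\perp\psi$ of a perturbation satisfy
\begin{equation}\label{eq:LE}
\p_tf+U\p_\theta f=\frac{\p_r\Omega}{r}\,\p_\theta\psi,\qquad
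\Delta\psi=f,\qquad \p_\theta\psi|_{r=r_1,r_2}=0 .
\end{equation}
The rotationally symmetric part of the perturbation is conserved and we subtract
it. The other wave numbers $k$ decouple, and by complex conjugation it suffices
to treat $k\ge1$. Put $y=\log r\in I=[\log r_1,\log r_2]$, $\tau=kt$ and
$\omega=r^2\hat f(t,k,r)$. Writing $\psi$ also for its Fourier coefficient and
primes for $\p_y$, we obtain
\begin{equation}\label{eq:mode}
\p_\tau\omega+iL\omega=0,\qquad L\omega=U\omega-b\psi,\qquad
\Delta_k\psi=\omega,\qquad \psi|_{\p I}=0,
\end{equation}
where $\Delta_k=\p_y^2-k^2$ and $b=U''+2U'$. For $b=U''$ this is the
linearization around a shear flow in a channel. The following is known in these
two settings.

\begin{itemize}
\item Zillinger \cite{Z} proves $\|v\|_{L^2}=O(t^{-1})$,
$\|v_r\|_{L^2}=O(t^{-2})$ and scattering in the annulus, for bilipschitz $U$ and
small $b$. He also describes the singularity that forms at the boundary.
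\item For monotone shear flows, Wei, Zhang and Zhao \cite{WZZ1} obtain these
rates under a spectral condition in place of smallness; see also Jia \cite{J}.
Monotone vortices in the plane are treated in \cite{BCV,CZ,IJ}.
\item At a non-degenerate interior critical point the vorticity is depleted, as
predicted by Bouchet and Morita \cite{BM} and proved in \cite{WZZ2}. The rates
$t^{-1}$ and $t^{-2}$ are then retained. This is shown for symmetric flows in
\cite{WZZ2}, for Kolmogorov flow in \cite{WZZ3}, and for one critical point and
$H^4$ data by Ionescu, Iyer and Jia \cite{IIJ}. Beekie, Chen and Jia \cite{BCJ}
recently proved optimal pointwise bounds on the torus, for two non-degenerate
critical points and $H^4$ data.
\item Bian and Grenier \cite{BG} give a local description of the solutions of
Rayleigh's equation near critical points of any order.
\item The effect of embedded eigenvalues on monotone flows is studied in
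\cite{RZ,LRWZ}.
\end{itemize}

To our knowledge, the rate of damping was not known when $U$ has a degenerate
critical point or a critical point on the boundary. We add the following to the
results above.

\begin{itemize}
\item The flow may have any number of critical points, of any finite order, in
any position and with coinciding values.
\item At the new kinds of critical points the rates $t^{-1},t^{-2}$ fail. We
find the correct rates, with matching lower bounds.
\item Only $H^1$ and $H^2$ data are needed, as in the monotone case.
\item Our hypotheses on the smooth flow $U$ are necessary for any algebraic rate.
\end{itemize}

\subsection{Main results}

The endpoints of $I$ are called \emph{walls}. The \emph{order} $n_p\ge2$ of a
critical point $p\in I$ is the order to which $U-U(p)$ vanishes at $p$. We say
that $U$ has \emph{finite type} if all orders are finite, which holds for
instance if $U$ is analytic and not constant. There are then finitely many
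critical points. An interior critical point of order $2$ is called
\emph{depleting}, and all others are called \emph{persistent}. At a persistent
point $b\psi=0$, so $|\omega(\tau,p)|$ is conserved.

Let $m$ be the largest order of a persistent point and $N$ the largest order of
any critical point. Each is set to $1$ if there is no such point. Define
\[
\alpha_1=\min\Big(1,\frac{3}{2m}\Big),\qquad
\alpha_2=\min\Big(2,\frac{5}{2m}\Big),\qquad
\alpha_0=\begin{cases}1,&m=1,\\ \frac1{2m},&m\ge2.\end{cases}
\]

\begin{defi}
For $\im c\ge0$ let $H_c=-\Delta_k+\frac{b}{U-c}$, where $\frac1{U-c}$ stands
for $\frac1{U-c-i0}$ if $c$ is real. A \emph{mode} of speed $c$ is a function
$0\ne\phi\in H^1_0(I)$ that solves $H_c\phi=0$ away from the critical points at
which $U=c$. It is \emph{neutral} if $c\in\R$ and \emph{growing} otherwise. We
denote by $\K$ the set of all $k\ge1$ that carry a mode.
\end{defi}

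Neutral modes correspond to the generalized embedded eigenvalues of
\cite{WZZ2,IIJ}.

\begin{thm}[Linear inviscid damping with sharp rates]\label{thm:main}
Let $U$ have finite type. Then $\K$ is finite. Let $f$ solve \eqref{eq:LE} with
a datum $f_0\in L^2$ that contains no wave number with $|k|\in\K\cup\{0\}$. Then
the following hold for $t\ge0$.
\begin{enumerate}
\item The velocity satisfies
\[
\|v(t)\|_{L^2}\lesssim\langle t\rangle^{-\alpha_1}\|f_0\|_{H^1},\qquad
\|v_r(t)\|_{L^2}\lesssim\langle t\rangle^{-\alpha_2}\|f_0\|_{H^2}.
\]
\item We have $\|f(t)\|_{L^2}\lesssim\|f_0\|_{L^2}$, the profile
$f(t,\theta+tU(r),r)$ has a limit $f_\infty$ in $L^2$, and
\[
\|f(t,\theta+tU(r),r)-f_\infty\|_{L^2}\lesssim
\langle t\rangle^{-\alpha_0}\|f_0\|_{H^2}.
\]
\item Let $0\ne f_0\in H^2$. If $m\ge2$, suppose that there is a persistent
circle of order $m$ on which $f_0$ does not vanish identically. Then
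$\|v(t)\|_{L^2}\sim t^{-\alpha_1}$ and $\|v_r(t)\|_{L^2}\sim t^{-\alpha_2}$ for
all large $t$, with constants depending on $f_0$.
\item If $f_0$ is smooth and vanishes to order $2n_p-2$ on each persistent
circle, then $\|v(t)\|_{L^2}=O(t^{-1})$ and $\|v_r(t)\|_{L^2}=O(t^{-2})$.
\end{enumerate}
Conversely, suppose that $k\in\K$, or that $U$ does not have finite type and
$k\ge1$ is arbitrary. Then there is a smooth datum of wave number $k$ for which
$\|v_r(t)\|_{L^2}$ is not $O(t^{-\alpha})$ for any $\alpha>0$.
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item If $U$ has no critical point, Theorem \ref{thm:decay} gives (1) with the
norms $H^{-1}_\theta H^1_r$ and $H^{-1}_\theta H^2_r$ of \cite{Z}. Unlike
\cite{Z}, we take $U$ smooth and $b$ real, and we do not revisit the blow-up of
higher norms at the boundary.
\item The rates come from a layer of width $t^{-1/m}$ around a persistent
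circle, in which the vorticity is not yet mixed. Pure transport would only give
$t^{-1/m}$ at an interior circle, so the nonlocal term still accelerates the
decay.
\item Every $m\ge2$ occurs for a flow with $\K=\emptyset$; see Corollary
\ref{cor:TC}.
\item The proof applies without change to $b=U''$, that is, to shear flows in a
periodic channel.
\item If $k$ carries only growing modes, the proof of \eqref{eq:D1} below applies
to the spectral subspace of $L$ that belongs to $U(I)$. We do not describe the
asymptotics in the presence of neutral modes.
\end{itemize}
\end{rem}

We write $\langle\omega(\tau),g\rangle$ as an oscillatory integral and study the
regularity of its amplitude. Several ideas are taken from earlier work. The dual
representation and the proof of limiting absorption by blow-up go back to
\cite{WZZ2}, and wave operators are used in \cite{WZZ3}. The favorable sign of
the inverse square potential at a critical point and the subtraction of
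$\omega_0/b$ are used in \cite{IJ,IIJ,BCJ}. Derivatives along the critical layer
and the extraction of boundary terms appear in \cite{Z,WZZ1,J,WZZhu}. The new
step is a weighted energy estimate for $H_c$ that holds at critical points of
every order, uniformly in $k$, for a range of weights wide enough to allow two
derivatives in $c$.

The article is divided as follows.
\begin{itemize}
\item Section \ref{sec:damping} converts regularity of a density into decay,
proves the lower bounds and gives examples.
\item Section \ref{sec:L2} contains the weighted estimate, the necessity of the
spectral condition, and $L^2$ stability and scattering.
\item Section \ref{sec:higher} treats higher regularity and completes the proof.
\item The appendices contain estimates for Cauchy integrals and boundary values,
and a uniqueness result for the model flow $x^n$.
\end{itemize}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner
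product of $L^2(I)$, and $\|u\|_s=\sum_{i\le s}k^{s-i}\|u^{(i)}\|$. Implicit
constants do not depend on $k$ unless $k$ is said to be fixed. We fix an even
cutoff $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac12,\frac12]$.

\section{Damping by regularity, lower bounds and examples}\label{sec:damping}

For $s=1,2$, elliptic regularity gives
\begin{equation}\label{eq:dual}
\|\psi\|_{2-s}\sim\sup\{|\langle\omega,g\rangle|:\
g\in C^\infty(I),\ g|_{\p I}=0,\ \|g\|_s\le1\}.
\end{equation}
The pairing on the right will be a sum of Fourier transforms
$\hat\Xi(\tau)=\int e^{-i\tau c}\Xi(c)\,dc$ of the following kind.

\begin{prop}[Damping by regularity]\label{prop:F}
Let $s\in\{1,2\}$, and let $\Xi\in L^1(\R)$ have compact support and be smooth
for $c\ne0$. Derivatives of $\Xi$ are taken on $\R\setminus\{0\}$.
\begin{enumerate}
\item Suppose $\|\Xi^{(s)}-\Theta/c\|_{L^1}+\|\Theta\|_{H^1(\R)}\le1$, where
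$\Theta=0$ if $s=1$, and $\Xi$ is continuous if $s=2$. Then
$|\hat\Xi(\tau)|\lesssim|\tau|^{-s}$.
\item Let $0<\alpha<s$ and $\alpha\ne1$. Suppose that $\|\Xi\|_{L^1}\le1$, that
$\int_{|c|\ge\la}|\Xi^{(s)}|\le\la^{\alpha-s}$ for $0<\la\le1$, and that $\Xi$
is continuous if $\alpha>1$. Then
$|\hat\Xi(\tau)|\lesssim\langle\tau\rangle^{-\alpha}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For a compactly supported function, the jump at $0$ is bounded by the $L^1$
norm of the derivative away from $0$. Hence $\Xi$ has variation $O(1)$ if $s=1$.
If $s=2$, the same holds for $\Xi'-\Theta(0)1_{|c|<1}\log|c|$, and the Fourier
transform of $1_{|c|<1}\log|c|$ is $O(1/|\tau|)$. By continuity $\Xi'$ is the
distributional derivative of $\Xi$, and the claim follows.

(2) Let $|\tau|\ge1$. For $|c|\le1$ we have $|\Xi^{(s-1)}|\le|c|^{\alpha-s}$. If
$\alpha<1$, it follows that $|\Xi^{(j)}|\lesssim|c|^{\alpha-1-j}$ for all $j<s$:
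for $s=2$, integrate from a point of $\pm[\frac12,1]$ where $|\Xi|\le2$. We then
estimate $\chi(\tau c)\Xi$ in $L^1$ and integrate the remainder by parts $s$
times. Both terms are $O(|\tau|^{-\alpha})$. If $\alpha>1$, apply the same
argument to $\Xi'$, with $(\alpha-1,1)$ in place of $(\alpha,s)$.
\end{proof}

The lower bounds follow from the upper bounds and from Duhamel's formula
\begin{equation}\label{eq:Duh}
e^{i\tau U}\omega(\tau)=\omega_0+ib\int_0^\tau e^{i\sigma U}\psi(\sigma)\,d\sigma .
\end{equation}

\begin{prop}[Lower bounds]\label{prop:low}
Fix $k$, a critical point $p$, and a continuous $\omega_0$ with
$\omega_0(p)\ne0$.
\begin{enumerate}
\item If $p$ is persistent of order $n$ and
$\|\psi(\tau)\|_{2-s}\lesssim\tau^{-\frac{2s+1}{2n}}$ for $s=1,2$, then the
reverse inequalities hold for all large $\tau$.
\item If $p$ has infinite order, then $\|\psi(\tau)\|$ is not
$O(\tau^{-\alpha})$ for any $\alpha>0$.
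\end{enumerate}
\end{prop}

\begin{proof}
We may assume $U(p)=0$. Let $B=I\cap[p-\delta,p+\delta]$, and suppose that the
quadratic mean of $\omega(\tau)-\omega_0(p)$ over $B$ is at most
$\varepsilon_1|\omega_0(p)|$, for a small absolute constant $\varepsilon_1$.
Testing \eqref{eq:dual} with a non-negative bump function supported in $B$ then
gives
\begin{equation}\label{eq:bump}
\|\psi(\tau)\|_{2-s}\gtrsim\delta^{s+1/2}.
\end{equation}

(1) Take $\delta=\varepsilon\tau^{-1/n}$, so that
$|\tau U|\lesssim\varepsilon^n$ on $B$. If $n\ge3$, then
$\|\psi\|_\infty\lesssim\|\psi\|^{1/2}\|\psi\|_1^{1/2}\lesssim\sigma^{-2/n}$ and
$|b|\lesssim\delta^{n-2}$ on $B$. Thus the last term of \eqref{eq:Duh} is
$O(\varepsilon^{n-2})$ on $B$. If $n=2$, then $p$ is a wall, so
$|\psi|\le\delta^{1/2}\|\psi'\|\lesssim\delta^{1/2}\sigma^{-3/4}$ on $B$, and
that term is $O(\varepsilon^{1/2})$. Hence \eqref{eq:bump} applies for a fixed
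small $\varepsilon$ and all large $\tau$.

(2) Suppose $\|\psi\|=O(\tau^{-\alpha})$ and take $\delta=\tau^{-\alpha/3}$. On
$B$, both $U$ and $b$ decay faster than every power of $\tau$. So
\eqref{eq:bump} applies and gives $\|\psi\|\gtrsim\tau^{-5\alpha/6}$, which is a
contradiction.
\end{proof}

\subsection{Powers of Taylor--Couette flow}

We use a classical fact \cite[Ch.~3, Thm.~8.1]{CL}. If a second order equation
with constant coefficients has distinct real exponents, then an integrable
perturbation of its coefficients on a half-line leaves the asymptotics of a
basis of solutions, and of their first derivatives, unchanged. Let $p$ be a
critical point of order $n$ and $c=U(p)$. Then
$\frac b{U-c}=\frac{n(n-1)}{(y-p)^2}+O(|y-p|^{-1})$. In the variable $\log|y-p|$
we find that, on each side of $p$, the equation $H_c\phi=0$ has a basis of
solutions asymptotic to
\begin{equation}\label{eq:Frob}
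|y-p|^{n}\qquad\text{and}\qquad|y-p|^{1-n}.
\end{equation}
In particular, a mode of speed $c$ satisfies $\phi^{(i)}=O(|y-p|^{n-i})$ for
$i\le2$, and it solves the equation across $p$.

The next criterion is the argument of Rayleigh and Fj\o rtoft, extended to
neutral modes.

\begin{prop}\label{prop:crit}
Let $U$ have finite type. Suppose that, for some $\gamma_0\in\R$ and
$\gamma_1\ge0$, we have $(\gamma_0+\gamma_1U)b>0$ wherever $U'\ne0$. Then
$\K\subset\{1\}$. If in addition $U$ is injective on the set of walls and
critical points, then $\K=\emptyset$.
\end{prop}

\begin{proof}
A mode satisfies
\begin{equation}\label{eq:en}
\int|\phi'|^2+k^2|\phi|^2+\frac{b}{U-c}|\phi|^2\,dy=0 .
\end{equation}
If $\im c>0$, put $\xi=\phi/(U-c)$. The imaginary and real parts give
$\int b|\xi|^2=0$ and $\int Ub|\xi|^2<0$, which contradicts the hypothesis.

If $c$ is real, the imaginary part is $\pi\sum b|\phi|^2/|U'|$, summed over the
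simple zeros of $U-c$. At these points $b$ has one strict sign, so $\phi$
vanishes at every zero of $U-c$. By Hardy's inequality $\phi\in H^2\subset C^1$.
The function $\phi_0=e^y(U-c)$ solves $\phi_0''=(1+\frac b{U-c})\phi_0$, and an
integration by parts turns \eqref{eq:en} into
\[
\int\phi_0^2\,|(\phi/\phi_0)'|^2+(k^2-1)|\phi|^2\,dy=0 .
\]
Thus $k=1$, and $\phi/\phi_0$ is constant on each of the intervals into which
the critical zeros of $U-c$ divide $I$. If such a constant is non-zero, then
$U=c$ at both ends of the interval, which injectivity excludes.
\end{proof}

\begin{cor}\label{cor:TC}
Let $U=(A+Br^{-2})^n$ with $n\ge2$ and $U(r_1)\ne U(r_2)$, and suppose that $U$
vanishes at some $r_0\in[r_1,r_2]$. Then $\K=\emptyset$. Moreover $m=n$, unless
$n=2$ and $r_1<r_0<r_2$, in which case $m=1$.
\end{cor}

\begin{proof}
The only critical radius is $r_0$, and
$b=4n(n-1)B^2r^{-4}(A+Br^{-2})^{n-2}$. Hence $Ub>0$ for $r\ne r_0$.
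\end{proof}

\section{Scattering formulation and $L^2$ stability}\label{sec:L2}

From now on $U$ has finite type.

\subsection{Local scales and modified spaces}\label{sec:scales}

We work near a fixed value $c_0\in U(I)$. Subtracting a constant from $U$, we
assume $c_0=0$. Let $P$ be the set of critical zeros of $U$ and $Q$ the set of
simple zeros. For $p\in P\cup Q$ let $I_p=I\cap[p-\epsilon,p+\epsilon]$. We take
$\epsilon$ so small that these intervals are disjoint, that $I_p\setminus\{p\}$
contains no wall and no critical point, and that $b\ne0$ on $I_p$ if $p$ is
depleting. The unions over $P$ and over $Q$ are denoted by $I_P$ and $I_Q$.

Let $\im c\ge0$ and $0<\la=|c|\le\la_0$, with $\la_0$ small. On $I_p$ with
$p\in P$ put
\[
\delta_p=\la^{1/n_p},\qquad d=\frac{|y-p|}{\epsilon},\qquad
\rho=\frac{|y-p|+\delta_p}{\epsilon+\delta_p},\qquad \nu=\rho^{n_p},
\]
and put $d=\rho=\nu=1$ outside $I_P$. Thus $\rho$ is the local length scale,
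$\nu$ is the local size of $U-c$, and we have $d\le\rho$ and $\la\lesssim\nu$.

To isolate the zeros of $U-c$, let $\eta=\chi(U/4\la)-\chi(2U/\la)$ on $I_P$,
let $\eta=\chi((y-p)/\epsilon)$ on $I_p$ for $p\in Q$, and let $\eta=0$
elsewhere. A \emph{layer} $J$ is a component of $I_Q$ or of
$I_P\cap\{\la/8\le|U|\le8\la\}$. The layers cover the support of $\eta$, and
\[
d\sim\rho\sim|J|\ \text{ and }\ |U'|\sim\nu/\rho\ \text{ on }J,\qquad
|U-c|\gtrsim\nu\ \text{ where }\eta\ne1 .
\]
We write $\mu\in S(M_0)$ if
$|\p_y^i\p_c^j\mu|\lesssim_{i,j}M_0\rho^{-i}\nu^{-j}$, where $\p_c$ acts in the
real direction. Taylor's formula gives
\begin{equation}\label{eq:symb}
b\in S(\nu\rho^{-2}),\qquad a:=\frac{\eta}{U'}\in S(\rho/\nu),\qquad
a_0:=\frac{1-\eta}{U-c}\in S(1/\nu).
\end{equation}

\begin{defi}
For $\phi\in H^1(I)$ let $\|\phi\|_X=\|\phi'\|+\|(k+\rho^{-1})\phi\|$, and let
$X^*$ be the dual of $(H^1_0,\|\cdot\|_X)$. Fix a smooth $\chi_Q:I\to[0,1]$ equal
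to $1$ on $I_Q$ and to $0$ on $I_P$, and put $\varkappa=k^{\chi_Q}$. A
\emph{weight} is a function $W=\varkappa^l\rho^\sigma$, where $l\in\{0,1,2\}$
and $\sigma$ takes a constant value $\sigma_p$ on each $I_p$, $p\in P$. It is
\emph{admissible} if $|\sigma_p|\le n_p-\frac23$ for all $p\in P$.
\end{defi}

Weights satisfy $|W'|\lesssim(k+\rho^{-1})W$. Bounded functions with derivative
$O(k+\rho^{-1})$ are multipliers on $X$ and $X^*$, and
\begin{equation}\label{eq:Sob}
|\phi|\lesssim\min(\rho,1/k)^{1/2}\|\phi\|_X .
\end{equation}
For dyadic $\la\in\{\la_0,\la_0/2,\dots\}$ let
\[
E_\la=\{c\in\R:\la/2\le|c|\le\la\},\qquad
[h]_\la=\Big(\frac1\la\int_{E_\la}|h(c)|^2dc\Big)^{1/2}.
\]
The scales and norms above vary by bounded factors on $E_\la$, so we do not
distinguish $\la$ from $|c|$ there. The next lemma is proved in Appendix
\ref{app:A}.

\begin{lem}\label{lem:C}
Let $W$ be a weight, $\mu\in S(M_0)$ and $M=WM_0\rho/\nu$. Put
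$\mathcal N(c)=\|W\mu u/(U-c)\|_{X^*}$.
\begin{enumerate}
\item $\mathcal N\lesssim\|Mu\|+\sum_J\|M\min(d,1/k)u'\|_{L^2(J)}$.
\item If $u$ is independent of $c$ and vanishes on $I_Q$, then
$[\mathcal N]_\la\lesssim\|M(d/\rho)^{1/4}u\|$.
\item If $u$ is independent of $c$ and supported in $I_Q$, then
$\|\mathcal N\|_{L^2(-\la_0,\la_0)}\lesssim\|Mu\|$.
\item If $u\in H^1_0$, then
$|\int_J\frac{\eta b|u|^2}{U-c}|\lesssim\|u/\rho\|_{L^2(J)}\|u\|_X$ for each
layer $J$.
\end{enumerate}
\end{lem}

\subsection{Limiting absorption and obstructions}

\begin{prop}[Weighted limiting absorption]\label{prop:LAP}
There are $R$ and $\la_0>0$ such that, with
$O=\{y\in I:\operatorname{dist}(y,P)\ge1/R\}$,
\begin{equation}\label{eq:LAP0}
\|W\phi\|_X\lesssim\|WH_c\phi\|_{X^*}+\|W\phi\|_{L^2(O)}
\end{equation}
for all $k$, all admissible $W$, all $\phi\in H^1_0$, and all $c$ with
$\im c\ge0$ and $0<|c|\le\la_0$. For those $k$ that have no mode of speed $0$,
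the operator $H_c:H^1_0\to H^{-1}$ is invertible and
\begin{equation}\label{eq:LAP}
\|W\phi\|_X\lesssim\|WH_c\phi\|_{X^*}.
\end{equation}
\end{prop}

\begin{proof}
With $u=W\phi$ we have
\[
\re\langle WH_c\phi,u\rangle=\int|u'|^2+
\Big(k^2-\frac{W'^2}{W^2}+\re(ba_0)\Big)|u|^2
+\re\int\frac{\eta b|u|^2}{U-c}.
\]
Consider the region $R\delta_p\le|y-p|\le1/R$ for $p\in P$ and large $R$. There
$\eta=0$, and $(y-p)^2ba_0$ is as close to $n_p(n_p-1)$ as we wish. On the other
hand,
\[
(y-p)^2\,W'^2/W^2\le(n_p-\tfrac23)^2<n_p(n_p-1).
\]
We can therefore fix $R$ so that the coefficient of $|u|^2$ is
$\gtrsim k^2+\rho^{-2}$ in these regions, and so that they do not meet the
layers. Elsewhere the coefficient is at least $k^2/2-C\rho^{-2}$, because
$|\varkappa'|\lesssim\varkappa\log k$. Lemma \ref{lem:C}(4) and Young's
inequality give
\[
\|u\|_X\lesssim\|WH_c\phi\|_{X^*}
+\sum_{p\in P}\|u/\rho\|_{L^2(|y-p|\le R\delta_p)}+\|u\|_{L^2(O)} .
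\]

If \eqref{eq:LAP0} or \eqref{eq:LAP} fails for every $\la_0$, there is a sequence
$(c,k,W,\phi)$ with $c\to0$, $\|u\|_X=1$ and $\|WH_c\phi\|_{X^*}\to0$. Along a
subsequence, one of the remaining terms on the right stays bounded below. If it
is \eqref{eq:LAP0} that fails, we may assume that this is not the last term. In
the limits below, the singular coefficient is handled by an integration by parts
with $\frac1{U-c}=\frac1{U'}\p_y\log(U-c)$. The logarithms converge in $L^2$
near simple zeros, and $\phi$ converges weakly in $H^1_{loc}$ and locally
uniformly.

\emph{Concentration at $p\in P$.} Since $k\|u\|\le1$, the product $k\delta_p$ is
bounded. Let $n=n_p$ and
$\tilde\phi(x)=\delta_p^{\sigma_p-1/2}\phi(p+\delta_px)$. Then
$\langle x\rangle^{\sigma_p-1}\tilde\phi$ and
$\langle x\rangle^{\sigma_p}\tilde\phi'$ are bounded in $L^2$ on the rescaled
interval $I_p$. Along a subsequence $k\delta_p\to\kappa$ and $c/\la\to z$.
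Moreover $U/\la\to V=\gamma x^n$ and $\delta_p^2b/\la\to V''$ in
$C^\infty_{loc}$, with $\gamma\ne0$. We obtain a non-zero limit that solves
\[
-\tilde\phi''+\kappa^2\tilde\phi+\frac{V''}{V-z}\tilde\phi=0,\qquad
\langle x\rangle^{-n-1/3}\tilde\phi\in L^2,
\]
on $\R$ or, if $p$ is a wall, on a half-line with $\tilde\phi(0)=0$. This
contradicts Lemma \ref{lem:model}, and \eqref{eq:LAP0} is proved.

\emph{Concentration in $O$.} Now $k$ is bounded, and we may take it constant.
The limit $\phi\in H^1_{loc}(I\setminus P)$ is non-zero, solves $H_0\phi=0$ away
from $P$, and vanishes at the walls outside $P$. Since
$d^{\,n_p-5/3}\phi\in L^2(I_p)$, the second solution in \eqref{eq:Frob} does not
occur. Hence $\phi$ is a mode of speed $0$, which proves \eqref{eq:LAP}.

Finally, $H_c$ is bounded below and equal to its transpose, so it is invertible.
\end{proof}

\begin{lem}\label{lem:obs}
Fix $k$ and let $\phi$ be a mode of speed $0$. Let
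$\omega_0\in C_c^\infty(\{U\ne0\})$ satisfy $\int\omega_0\phi/U\ne0$. If
$\Phi_\la\in H_0^1$ solves $H_{i\la}\Phi_\la=-\omega_0/(U-i\la)$, then
$\|\Phi_\la\|$ is not $O(\la^{\alpha-1})$ as $\la\downarrow0$ for any
$\alpha\in(0,1)$.
\end{lem}

\begin{proof}
Suppose it is. By \eqref{eq:LAP0}, $\|\Phi_\la/\rho\|_X\lesssim\la^{\alpha-1}$.
Integrating the equation once shows that
$\Phi_\la'-\frac{b\Phi_\la}{U'}\log(U-i\la)=O(\la^{\alpha-1})$ on $I_Q$. Hence
$\|\Phi_\la\|_{W^{1,q}(I_Q)}\lesssim\la^{\alpha-1}$ for all $1<q<\infty$.
Testing the equations for $\Phi_\la$ and $\phi$ against each other gives
\[
-\int\frac{\omega_0\phi}{U-i\la}
=\int b\,\Phi_\la\phi\,\Big(\frac1{U-i\la}-\frac1{U-i0}\Big).
\]
We split the right side with the cutoff $\eta1_{I_Q}$. Away from $Q$ we have
$|\phi|\lesssim|U|$ by \eqref{eq:Frob}, so the integrand is
$O(\la\rho^{-2}|\Phi_\la|)$ and contributes $O(\la^\alpha)$. Near $Q$ we
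integrate by parts and use
$\|\log(U-i\la)-\log(U-i0)\|_{L^{q'}(I_Q)}\lesssim\la^{1-1/q}$. This part is
$O(\la^{\alpha-1/q})$. For large $q$ the right side therefore tends to $0$,
whereas the left side does not.
\end{proof}

\begin{cor}\label{cor:K}
The set $\K$ is finite. For each $k\in\K$ there is a smooth $\omega_0$ for which
$\|\psi(\tau)\|$ is not $O(\tau^{-\alpha})$ for any $\alpha>0$.
\end{cor}

\begin{proof}
For large $k$ the last term in \eqref{eq:LAP0} can be absorbed. Then there is no
mode with $0<|c-c_0|\le\la_0$, and by Lemma \ref{lem:obs} there is none with
$c=c_0$. Finitely many such discs cover a neighborhood of $U(I)$. Outside of it
$b/(U-c)$ is bounded, so $H_c$ is coercive for large $k$. Hence $\K$ is finite.

Now let $\phi$ be a mode of speed $c$. If $c\notin U(I)$, put $\xi=\phi/(U-c)$.
Then $\int(L\omega)\xi=c\int\omega\xi$, so
$\int\psi\,\Delta_k\xi=e^{-ic\tau}\int\omega_0\xi$ does not decay for suitable
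$\omega_0$. If $c\in U(I)$, assume $c=0$ and take $\omega_0$ as in Lemma
\ref{lem:obs}. Suppose $\|\psi\|=O(\tau^{-\alpha})$ with $0<\alpha<1$. By
\eqref{eq:Duh}, the integral
$\Phi_\la=i\int_0^\infty e^{-\la\tau}\psi\,d\tau$ converges in $H^2$. It solves
the equation of Lemma \ref{lem:obs} and has norm $O(\la^{\alpha-1})$, which is a
contradiction.
\end{proof}

\subsection{$L^2$ stability}

From now on $k\notin\K$. We cover $U(I)$ by finitely many intervals
$|c-c_0|<\la_0$ as in Proposition \ref{prop:LAP}. The values of $U$ at critical
points and at walls are among their centers. For smooth $u$ put
\[
R_cu=-H_c^{-1}\frac{u}{U-c},\qquad Ku(y)=(R_{U(y)}u)(y),\qquad
\W=1+bK,\qquad\widetilde\W=1+Kb .
\]
For non-real $c$ we have $R_c=\Delta_k^{-1}(L-c)^{-1}$. If $g|_{\p I}=0$, then
\begin{equation}\label{eq:Gdef}
g+R_c(bg)=-H_c^{-1}\Delta_kg .
\end{equation}

\begin{lem}[Scattering formulation]\label{lem:rep}
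Let $\omega_0$ and $g$ be smooth with $g|_{\p I}=0$, and let $F=\W\omega_0$ and
$G=\widetilde\W g$. Then
$\langle\omega(\tau),g\rangle=\int_Ie^{-i\tau U}F\,\overline G\,dy$.
\end{lem}

\begin{lem}\label{lem:K}
We have $\|bKu\|+\|K(bu)\|\lesssim\|u\|$. For fixed $k$ and $u\in L^2$, we have
$\|bK(e^{-i\tau U}u)\|\to0$ as $\tau\to\infty$.
\end{lem}

\begin{thm}[$L^2$ stability and scattering]\label{thm:L2}
We have $\|\omega(\tau)\|\lesssim\|\W\omega_0\|\lesssim\|\omega_0\|$, and
$e^{i\tau U}\omega(\tau)\to\W\omega_0$ in $L^2$ as $\tau\to\infty$.
\end{thm}

\begin{proof}
By the two lemmata, $e^{-i\tau L}=\widetilde\W^*e^{-i\tau U}\W$ with bounded
factors. This gives the estimate and, for $\tau=0$, shows that $\W$ is bounded
below. From $R_cL=\Delta_k^{-1}+cR_c$ we obtain $\W L=U\W$. Therefore, with
$F=\W\omega_0$,
\[
\|\omega(\tau)-e^{-i\tau U}F\|\lesssim\|\W\omega(\tau)-\W e^{-i\tau U}F\|
=\|bK(e^{-i\tau U}F)\|\to0 .\qedhere
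\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rep}]
Since $L-U$ is compact and there are no modes, the spectrum of $L$ is $U(I)$.
Away from the centers, $H_c:H^1_0\to H^{-1}$ and $R_c\omega_0$ are continuous up
to the real axis, by the integration by parts used in Proposition
\ref{prop:LAP}. Near a center, \eqref{eq:LAP} and Lemma \ref{lem:C}(1) give
$\|R_c\omega_0\|_X=O(\|\rho/\nu\|)=O(\la^{1/N-1})$, which is integrable in
$\re c$. The lower half-plane is treated by complex conjugation. We may thus
collapse the contour in Dunford's formula. With $\Phi_\pm=R_{c\pm i0}\omega_0$,
this gives
\[
\langle\omega(\tau),g\rangle=\frac1{2\pi i}\int_\R e^{-i\tau c}
\langle\Phi_+-\Phi_-,\Delta_kg\rangle\,dc .
\]
Plemelj's formula yields
$H_{c-i0}(\Phi_+-\Phi_-)=-2\pi i\,(\omega_0+b\Phi_+)\,\delta(U-c)$. Since
$H_{c-i0}$ is the adjoint of $H_{c+i0}$, it follows from \eqref{eq:Gdef} that
\[
\langle\Phi_+-\Phi_-,\Delta_kg\rangle
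=2\pi i\sum_{U(y)=c}\frac{F\overline G}{|U'|}(y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:K}]
It suffices to work on $\{|U|\le\la_0\}$, near one center. Here and in Section
\ref{sec:higher} we use
\begin{equation}\label{eq:varpi}
\vt=\frac1{6N},\qquad\varpi_\la=(\la/\nu)^\vt(d/\rho)^{1/4},\qquad
\sup_y\sum_{\la\text{ dyadic}}\varpi_\la^2\lesssim1 .
\end{equation}
At points with $U(y)=c$ we have $|dy|\sim(\rho/\nu)|dc|$. Hence \eqref{eq:Sob}
and \eqref{eq:LAP} give, for admissible $W$,
\begin{equation}\label{eq:trace}
\|W\rho^{-1}(\nu/\la)^{1/2}Ku\|_{L^2(U\in E_\la)}
\lesssim\big[\|Wu/(U-c)\|_{X^*}\big]_\la .
\end{equation}
If $u$ is supported in $I_Q$, take $W=\rho\nu^{-1/2}$. Summing over $\la$ and
using Lemma \ref{lem:C}(3), we get $\|Ku\|\lesssim\|u\|$. If $u$ vanishes on
$I_Q$, apply \eqref{eq:trace} to $u$ with $W=\nu^{1-\vt}/\rho$, and to $bu$ with
$W=\rho\nu^{-\vt}$. Lemma \ref{lem:C}(2) and $|b|\lesssim\nu\rho^{-2}$ then yield
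\[
\|bKu\|_{L^2(U\in E_\la)}+\|K(bu)\|_{L^2(U\in E_\la)}\lesssim\|\varpi_\la u\| .
\]
The first claim follows from \eqref{eq:varpi}.

For the second claim we may now assume that $u$ is smooth and supported away from
the walls and the critical points. Then \eqref{eq:trace} with
$W=\rho\nu^{-1/2}$ and Plancherel's theorem give
\[
\|K(e^{-i\tau U}u)\|^2\lesssim_u\int_\R\Big\|\frac{e^{-i\tau U}u}{U-c}\Big\|^2_{H^{-1}}dc
=2\pi\int_\tau^\infty\|e^{-i\sigma U}u\|_{H^{-1}}^2d\sigma=O(1/\tau).\qedhere
\]
\end{proof}

\section{Higher regularity and boundary layers}\label{sec:higher}

\begin{thm}[Decay for each wave number]\label{thm:decay}
Let $k\notin\K$, $s\in\{1,2\}$ and $\tau>0$, and let $\omega_0$ be smooth. Then
\begin{align}
\|\psi(\tau)\|_{2-s}&\lesssim k^{-2s}\langle\tau/k^N\rangle^{-\alpha_s}
\|\omega_0\|_s,\label{eq:D1}\\
\|\psi(\tau)\|_{2-s}&\lesssim\tau^{-s}\Big(\|\omega_0\|_s+\sum_p\sum_{i\le s}
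\big\||y-p|^{i-s(n_p-1)}\omega_0^{(i)}\big\|\Big),\label{eq:D2}\\
\|b\psi(\tau)\|&\lesssim\tau^{-2}\Big(\|\omega_0\|_2+\sum_p\sum_{i\le2}
\big\||y-p|^{i-n_p}\omega_0^{(i)}\big\|\Big),\label{eq:D3}
\end{align}
where $p$ runs over the persistent points.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The finiteness of $\K$ and the converse statement are Corollary \ref{cor:K} and
Proposition \ref{prop:low}(2). The norms $\|v\|_{L^2}$ and $\|v_r\|_{L^2}$ are
comparable to the $\ell^2_k$ norms of $k^{s-1}\|\psi\|_{2-s}$ for $s=1$ and
$s=2$. Since $(N-1)\alpha_s\le s+\frac12$, part (1) follows from \eqref{eq:D1}
and density. Part (4) follows from \eqref{eq:D2}.

The bound and the convergence in (2) follow from Theorem \ref{thm:L2}. For $m=1$
the rate follows by inserting \eqref{eq:D3} into \eqref{eq:Duh}. For $m\ge2$ and
large $\tau$, put $\delta=\tau^{-1/m}$ and split off
$\sum_p\chi((y-p)/\delta)\omega_0$, summed over the persistent points. This part
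has $L^2$ norm $O(\delta^{1/2}\|\omega_0\|_2)$, and we apply Theorem
\ref{thm:L2} to it. For the remainder, the bracket in \eqref{eq:D3} is
$O(\delta^{1/2-m}\|\omega_0\|_2)$. Hence
\[
\|e^{i\tau U}\omega(\tau)-\W\omega_0\|\lesssim
(\delta^{1/2}+\tau^{-1}\delta^{1/2-m})\|\omega_0\|_2
=2\tau^{-\frac1{2m}}\|\omega_0\|_2 .
\]

For $m\ge2$, part (3) is Proposition \ref{prop:low}(1), applied to a wave number
with $\omega_0(p)\ne0$. For $m=1$, fix a wave number with $\omega_0\ne0$. Then
$\W\omega_0\ne0$, so $\langle\W\omega_0,\zeta\rangle\ne0$ for some smooth $\zeta$
supported in the interior of $I$. Taking $g=e^{-i\tau U}\zeta$ in
\eqref{eq:dual} gives $\|\psi\|_{2-s}\gtrsim\tau^{-s}$.
\end{proof}

To prove Theorem \ref{thm:decay}, we return to the setting of Section
\ref{sec:scales}, now with real $c$, and fix $s$. We write
$u^\sharp=\sum_{i\le s}d^i|u^{(i)}|$. The symbol $e_\la$ denotes any sequence
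with $\sum_{\la\text{ dyadic}}e_\la^2\lesssim1$; it may change from line to line.

\subsection{Derivatives along the critical layers}

Let $Z=\p_c+a\p_y$. Then $Z\frac1{U-c}=\frac{a_0}{U-c}$. A \emph{branch} is a
component of $\{0<|U|\le\la_0\}$. It is \emph{regular} if it lies in $I_Q$ and
\emph{critical} otherwise. On a branch we use $c=U(y)$ as a coordinate, with
derivative $D$. The derivative of $\Phi(y,U(y))$ is then $(Z\Phi)(y,U(y))$.

Let $u$ and $h_0$ be smooth and independent of $c$, with $\|u\|_s\lesssim1$ and
$\operatorname{supp}h_0\subset I_P$. We consider
\begin{equation}\label{eq:Phi}
\Phi=H_c^{-1}h,\qquad h=-\frac u{U-c}+h_0 .
\end{equation}
For $c\ne0$, all $Z^j\Phi$ belong to $H^1$ and are continuous in $c$. Indeed,
near $c_1\ne0$ choose diffeomorphisms $Y_c$ of $I$, smooth in $c$, with
$U\circ Y_c-c=U-c_1$ near the zeros of $U-c_1$. The pulled back problem depends
smoothly on $c$, and $\p_c$ corresponds to $Z$ near these zeros. Away from them
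the equation is regular.

The field $Z$ is tangent to the walls, except to those in $Q$. We denote the
walls in $Q$ by $w$. Let $\phi_w$ solve $H_c\phi_w=0$ with value $1$ at $w$ and
$0$ at the other wall. We remove a boundary layer from the second derivative by
setting
\[
\Phi_0=\Phi,\qquad\Phi_1=Z\Phi,\qquad
\Phi_2=Z^2\Phi-\frac1c\sum_w\gamma_w\phi_w,\qquad
\gamma_w=\frac{u(w)}{U'(w)^2}.
\]

\begin{prop}\label{prop:Z}
Let $W_0=\rho^\sigma$ with $(s-1)(1-n_p)\le\sigma_p\le1-s$, and let
\[
A_\la=\big\|(\la/\nu)^\vt W_0\,\rho\,(\nu^{-1}u^\sharp+h_0^\sharp)\big\|
+\la^\vt|\log\la| .
\]
Put $\beta_j=-\vt$ for $j<s$ and $\beta_s=\vt-1$. Then, for $0\le j\le s$ and
$\beta\le\beta_j$,
\[
\big[\|\varkappa^{s-j}W_0\nu^{j+\beta}\Phi_j\|_X\big]_\la\lesssim\la^\beta A_\la .
\]
\end{prop}

\begin{proof}
We use induction on $j$. As $\nu\gtrsim\la$, it suffices to treat
$\beta\ge-j-\vt$. Then $-\vt\le j+\beta\le s-1+\vt$, and since
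$n_p\vt\le\frac16$, the weight $W=\varkappa^{s-j}W_0\nu^{j+\beta}$ is admissible.
We have
\[
[Z,H_c]=2a'\p_y^2+a''\p_y+\frac{ab'+a_0b}{U-c}.
\]
Commuting once more and using \eqref{eq:symb}, we find
\[
H_c\Phi_j=Z^jh+\sum_{i<j}C_{j-i}\Phi_i .
\]
Here each $C_l$ has the form $\mu_2\p_y^2+\mu_1\p_y+\frac{\mu_0}{U-c}$ with
$\mu_2\in S(\nu^{-l})$, $\mu_1\in S(\nu^{-l}\rho^{-1})$ and
$\mu_0\in S(\nu^{1-l}\rho^{-2})$.

\emph{Commutators.} An integration by parts and Lemma \ref{lem:C}(1) give
\begin{equation}\label{eq:comm}
\|WC_l\phi\|_{X^*}\lesssim\|W\nu^{-l}\phi\|_X .
\end{equation}
These terms are therefore controlled by the induction hypothesis, with the same
$\beta$.

\emph{Source.} The function $Z^jh$ is a sum of terms $\mu u^{(i)}/(U-c)$ and
$\mu h_0^{(i)}$, with $i\le j$ and $\mu\in S(\rho^i\nu^{-j})$. For $i\ge1$ the
symbol $\mu$ is supported in the layers, where $\rho\sim d$. We split these terms
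according to the position of $y$.
\begin{itemize}
\item On $I_P$, Lemma \ref{lem:C}(2) gives the bound
$\|\nu^\beta W_0\rho(\nu^{-1}u^\sharp+h_0^\sharp)\|$.
\item Outside $I_P\cup I_Q$ only $i=0$ occurs, and we obtain $k^s\|u\|\lesssim1$.
\item On $I_Q$ we obtain $O(1)$ from Lemma \ref{lem:C}(1) if $j<s$, and
$O(\la^{-1/2})$ from Lemma \ref{lem:C}(3) if $j=s$.
\end{itemize}
Since $\beta\le\beta_j\le-\vt$, each of these is $O(\la^\beta A_\la)$.

\emph{Boundary values.} Let $\chi_w=\chi(2k(y-w)/\epsilon)$. We apply
\eqref{eq:LAP} to the function $\Phi_j-\sum_w\Phi_j(w)\chi_w$, which lies in
$H_0^1$. As $\|W\chi_w\|_X+\|WH_c\chi_w\|_{X^*}\lesssim k^{s-j+1/2}$, it remains
to show
\begin{equation}\label{eq:bv}
k^{s-j+1/2}[\Phi_j(w)]_\la\lesssim\la^{\beta_j}A_\la,\qquad 1\le j\le s .
\end{equation}
Near $w$ we have $a=1/U'$, and $\Phi_1(w)=a\Phi'(w)$. Lemma \ref{lem:wall} and
the case $j=0$ give
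\[
k^{s-1/2}[\Phi'(w)]_\la\lesssim|\log\la|\,k^{s-1}\|u\|_1+\la^{-\vt}A_\la
\lesssim\la^{-\vt}A_\la .
\]
This proves \eqref{eq:bv} for $j=1$.

Now let $j=s=2$. Near $w$ we have $Z^2=\p_c^2+2a\p_yZ-(a\p_y)^2$, and
\eqref{eq:Phi} gives $\Phi''(w)=-u(w)/c$. By the choice of $\gamma_w$, therefore,
\[
\Phi_2(w)=2a\Phi_1'(w)-aa'\Phi'(w).
\]
We apply Lemma \ref{lem:wall} to $\Phi_1$. By \eqref{eq:line}, the integral
$\int\chi_wZh=-\int\frac{\chi_wau'}{U-c}$ has $L^2(dc)$ norm
$O(\|u'\|)=O(1/k)$. An integration by parts gives
$|\int\chi_wC_1\Phi|\lesssim|\Phi'(w)|+k^{1/2}\|\Phi\|_{1,I_w}$, where
$\|\cdot\|_{1,I_w}$ is the norm $\|\cdot\|_1$ on $I_w$. Together with the cases
$j=0,1$, this yields
\[
k^{1/2}[\Phi_2(w)]_\la\lesssim\la^{-1/2}+|\log\la|\la^{-\vt}A_\la
\lesssim\la^{\vt-1}A_\la .\qedhere
\]
\end{proof}

\begin{lem}[The boundary layer]\label{lem:bl}
We have $\|\rho^\sigma\phi_w\|_X\lesssim k^{1/2}$ for admissible $\rho^\sigma$.
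On regular branches, $|\phi_w|\lesssim1$ and $|D\phi_w|\lesssim k+|\log\la|$.
Moreover, $\phi_w(y,U(y))$ and $Ku(y)$, for smooth $u$, extend continuously to
the points of $Q$, and $Ku(w)=0$.
\end{lem}

\begin{proof}
The first bound is \eqref{eq:LAP} for $\phi_w-\chi_w$. By Lemma \ref{lem:wall},
the boundary values of $Z\phi_w$ are $O(k+|\log\la|)$. Since
$H_cZ\phi_w=C_1\phi_w$, the estimates \eqref{eq:LAP} and \eqref{eq:comm} give
$\|\nu^{1/2}Z\phi_w\|_X\lesssim k^{1/2}(k+|\log\la|)$. The pointwise bounds
follow from \eqref{eq:Sob}.

Now fix $k$. If $u$ vanishes near $P$, then $R_cu$ stays bounded in $H^1_0$ as
$c\to0$ from either side. Two distinct weak limit points would differ by a mode,
so $R_cu$ converges uniformly. The same argument applies to $\phi_w$. For general
$u$, \eqref{eq:LAP} with $W=\nu/\rho$ and Lemma \ref{lem:C}(1) give
$\sup_{I_Q}|R_cu|\lesssim\|u\|+\|d\,u'\|$. In this norm $u$ can be approximated
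by smooth functions that vanish near $P$.
\end{proof}

Combining Proposition \ref{prop:Z} with \eqref{eq:Sob}, we obtain
\begin{align}
[\Phi_j]_\la&\lesssim k^{j-s-1/2}\la^{\beta_j}A_\la
&&\text{on a regular branch},\label{eq:reg}\\
[\la^jD^j\Phi]_\la&\lesssim\delta_p^{1/2}W_0^{-1}A_\la
&&\text{on a critical branch at }p.\label{eq:cri}
\end{align}
In \eqref{eq:cri} the weight is evaluated at $\rho\sim\delta_p$. The boundary
layer is included there, since by Lemma \ref{lem:bl} it contributes only
$O(\la\delta_p^{1/2}W_0^{-1})$.

\subsection{Splitting the data}

For $p\in P$ and dyadic $\la$ put
\[
T_p\phi=\chi\Big(\frac{k(y-p)}\epsilon\Big)\sum_{i<s}\phi^{(i)}(p)(y-p)^i,\qquad
T=\sum_{p\in P:\ k\delta_p\le1}T_p .
\]

\begin{lem}\label{lem:T}
Let $p\in P$, and let $\phi$ have norm $\|\phi\|_s\lesssim1$ on $I_p$. Then
\begin{align}
\big\|(\la/\nu)^\vt\rho^{-s}\big((\phi-T\phi)^\sharp
+\rho^2(\Delta_kT\phi)^\sharp\big)\big\|_{L^2(I_p)}&\le e_\la,\label{eq:T1}\\
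\big\|(\la/\nu)^\vt(\rho/\nu)^s\phi^\sharp\big\|_{L^2(I_p)}
&\lesssim\la^{-s}\big(\delta_p^{2s}e_\la+k^{1/2-s}\delta_p^{s+1/2}\big).
\label{eq:T2}
\end{align}
\end{lem}

\begin{proof}
The inequalities of Hardy and Sobolev give
\begin{equation}\label{eq:HS}
\|d^{-s}(\phi-T_p\phi)^\sharp\|_{L^2(I_p)}\lesssim1,\qquad
|\p_y^iT_p\phi|\lesssim k^{i+1/2-s}1_{d\le1/k}.
\end{equation}
By \eqref{eq:varpi}, the contribution of $\phi-T_p\phi$ to \eqref{eq:T1} is
square summable in $\la$. If $k\delta_p>1$, it remains to bound
$\|\rho^{-s}(T_p\phi)^\sharp\|$, which is $O((k\delta_p)^{-s})$. If
$k\delta_p\le1$, it remains to bound the term with $\Delta_kT_p\phi$, which is
\[
\lesssim k^{1/2}\|(\la/\nu)^\vt\|_{L^2(I_p\cap\{d\le1/k\})}
\lesssim(k\delta_p)^{n_p\vt}.
\]
Both bounds are square summable over their ranges of $\la$. This proves
\eqref{eq:T1}.

For \eqref{eq:T2}, we treat $\phi-T_p\phi$ in the same way, using
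$(\rho/\nu)^s\lesssim(\delta_p^2/\la)^s\rho^{-s}$. For $T_p\phi$ we use
$\|(\rho/\nu)^s\|_{L^2(I_p)}\sim\la^{-s}\delta_p^{s+1/2}$.
\end{proof}

\subsection{Regularity of the density}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Let $\|\omega_0\|_s\le1$, and let $g$ be as in \eqref{eq:dual}. By Lemma
\ref{lem:rep} and a partition of unity, it suffices to estimate $\hat\Xi(\tau)$
for
\[
\Xi(c)=\chi_0(c)\sum_{U(y)=c}\frac{F\overline G}{|U'|}(y),\qquad
\chi_0\in C_c^\infty(-\la_0,\la_0).
\]
By Lemma \ref{lem:K}, $\|\Xi\|_{L^1}\lesssim\|\omega_0\|\,\|g\|\le k^{-2s}$.

\emph{Step 1: splitting $F$ and $G$ on $E_\la$.} We use the weights
\[
W_F=(\rho/\nu)^{s-1},\qquad W_G=\rho^{1-s},\qquad W_FW_G=\nu^{1-s}.
\]
Let $g_0=g-Tg$. By \eqref{eq:Gdef}, $G=g_0+\Psi(y,U(y))$, where $\Psi$ solves
\eqref{eq:Phi} with $u=bg_0$ and $h_0=-\Delta_kTg$. This $u$ vanishes at the
walls, so $\Psi$ has no boundary layer. By \eqref{eq:T1},
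\begin{equation}\label{eq:Gsize}
\big\|(\la/\nu)^\vt W_G\big(\rho^{-1}g_0^\sharp
+\rho(\Delta_kTg)^\sharp\big)\big\|\le e_\la .
\end{equation}
Since $(bg_0)^\sharp\lesssim\nu\rho^{-2}g_0^\sharp$, the bounds \eqref{eq:reg}
and \eqref{eq:cri} hold for $\Psi$, with $W_0=W_G$ and with $e_\la$ in place of
$A_\la$.

Next let $\phi=T(\omega_0/b)$ on the intervals $I_p$ with $p$ depleting, and
$\phi=0$ elsewhere. Put $u=\omega_0-b\phi$ and $h_0=-\Delta_k\phi$, and let
$\Phi$ solve \eqref{eq:Phi}. Since $\W b=b\widetilde\W$, we have
$F=u+b\,\Phi(y,U(y))$. Let $A_\la$ be the quantity of Proposition \ref{prop:Z}
for $\Phi$, with $W_0=W_F$. If $P$ contains no persistent point, then
$\nu=\rho^2$, and \eqref{eq:T1} gives
\begin{equation}\label{eq:Agood}
A_\la\le e_\la .
\end{equation}
Otherwise let $n$ be the largest order of a persistent point in $P$, and put
$\alpha=\frac{2s+1}{2n}$. Then \eqref{eq:T1} and \eqref{eq:T2} give
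\begin{equation}\label{eq:Abad}
A_\la\lesssim\la^{2s/n-s}e_\la+k^{1/2-s}\la^{\alpha-s}.
\end{equation}

\emph{Step 2: critical branches.} Let $\Xi_p$ be the contribution to $\Xi$ of a
critical branch at $p$. For $j\le s$ we have
\[
[\la^jD^jF]_\la\lesssim\la\delta_p^{-3/2}W_F^{-1}A_\la,\qquad
[\la^jD^jG]_\la\lesssim\delta_p^{1/2}W_G^{-1}e_\la .
\]
For $b\Phi$ and $\Psi$ this follows from \eqref{eq:cri} and \eqref{eq:symb}. For
$u$ and $g_0$ it follows from
$[\la^jD^ju]_\la\lesssim\delta_p^{-1/2}\|u^\sharp\|_{L^2(J)}$, where $J$ is the
corresponding layer, together with the definition of $A_\la$ and
\eqref{eq:Gsize}. Since $|\la^jD^j(1/U')|\lesssim\delta_p/\la$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Xp}
\int_{E_\la}|\Xi_p^{(j)}|\,dc\lesssim\la^{s-j}A_\la e_\la,\qquad j\le s .
\end{equation}
In particular, $\sup_{E_\la}|\Xi_p|\lesssim\la^{s-1}A_\la$.

\emph{Step 3: regular branches.} Let $\Xi_Q$ be their total contribution. On
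these branches $F=\omega_0+b\Phi$ and $G=g+\Psi$. Moreover
\[
[D^j\omega_0]_\la+[D^jg]_\la\le k^{j-s}\la^{-1/2}e_\la,\qquad
|\omega_0|+|g|\lesssim k^{1/2-s}.
\]
Put $\Theta=0$ if $s=1$. If $s=2$, the boundary layer contributes $\Theta/c$ to
$\Xi_Q''$, where
\[
\Theta(c)=\chi_0(c)\sum_w\gamma_w\sum_{y\in I_Q,\ U(y)=c}
\frac{b\,\phi_w\overline G}{|U'|}.
\]
Every other term of $\Xi_Q^{(s)}$ is a bounded multiple of the product of
$D^i\omega_0$ or $\Phi_i$ with the conjugate of $D^jg$ or $\Psi_j$, where
$i+j\le s$. For the products $\omega_0\overline{\Psi_s}$ and $\Phi_s\overline g$
we use the bound in $L^\infty$, and for the others the Cauchy--Schwarz
inequality. Since $\beta_i+\beta_j\ge-1$, \eqref{eq:reg} gives
\begin{equation}\label{eq:XQ}
\int_{E_\la}|\Xi_Q^{(s)}-\Theta/c|\,dc\lesssim k^{-s}(A_\la+e_\la)e_\la .
\end{equation}

Let $s=2$. By Lemma \ref{lem:bl}, $\Xi_Q$ and $\Theta$ are continuous at $0$.
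This includes the branches that end at a wall, because $G(w)=0$. On the regular
branches, \eqref{eq:reg} gives $\|D^jG\|_{L^2}\lesssim k^{j-2}$ for $j=0,1$, and
hence $|G|\lesssim k^{-3/2}$. As $|\gamma_w|\lesssim k^{-3/2}$, Lemma
\ref{lem:bl} yields
\begin{equation}\label{eq:Theta}
\|\Theta\|_{H^1(\R)}\lesssim k^{-2}.
\end{equation}
By Step 2, $\Xi$ itself is continuous whenever $\la A_\la\to0$. This holds under
\eqref{eq:Agood}, and under \eqref{eq:Abad} if $\alpha>1$.

\emph{Step 4: proof of \eqref{eq:D1}.} Suppose first that \eqref{eq:Agood} holds.
We sum \eqref{eq:Xp} and \eqref{eq:XQ} over $\la$ and apply Proposition
\ref{prop:F}(1). This gives $|\hat\Xi|\lesssim\tau^{-s}$, and
$|\hat\Xi|\lesssim(k\tau)^{-s}$ if $P=\emptyset$. Together with the $L^1$ bound,
we obtain $k^{-2s}\langle\tau/k^2\rangle^{-s}$ and
$k^{-2s}\langle\tau/k\rangle^{-s}$, respectively.

Suppose next that \eqref{eq:Abad} holds. For $\la\le k^{-n}$, the estimates
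\eqref{eq:Xp}--\eqref{eq:Theta} give
\[
\int_{|c|\ge\la}|\Xi^{(s)}|\,dc\lesssim
\la^{2s/n-s}+k^{1/2-s}\la^{\alpha-s}+k^{-2}|\log\la|
\lesssim k^{1/2-s}\la^{\alpha-s}.
\]
Thus $k^{2s-n}\Xi(k^{-n}\,\cdot\,)$ satisfies the hypotheses of Proposition
\ref{prop:F}(2), up to a constant. Note that $\alpha\ne1$, since $2s+1$ is odd.
Hence $|\hat\Xi|\lesssim k^{-2s}\langle\tau/k^n\rangle^{-\alpha}$. Each of the
three bounds is at most $k^{-2s}\langle\tau/k^N\rangle^{-\alpha_s}$, which proves
\eqref{eq:D1}.

\emph{Step 5: proof of \eqref{eq:D2} and \eqref{eq:D3}.} We normalize the bracket
on the right side to $1$. In the case of \eqref{eq:D2}, a persistent point
contributes at most
$\|\varpi_\la d^{-s(n_p-1)}\omega_0^\sharp\|_{L^2(I_p)}$ to $A_\la$. So
\eqref{eq:Agood} holds, and Step 4 gives the claim.

For \eqref{eq:D3} let $s=2$ and $g=\Delta_k^{-1}(b\zeta)$, with $\zeta$ smooth and
$\|\zeta\|=1$. Then $\langle\omega,g\rangle=\langle b\psi,\zeta\rangle$ and
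$\|g\|_2\lesssim1$. At each persistent $p\in P$, of order $n$, we exchange the
two weights, so that $W_F=1/\rho$ and $W_G=\rho/\nu$ on $I_p$. Then
\eqref{eq:Agood} holds again. We also replace the Taylor polynomial in $T_pg$ by
the solution $\tilde g$ of $\Delta_k\tilde g=0$ that has the same value and
derivative at $p$ as $g$. Steps 2--4 apply once \eqref{eq:Gsize} is checked on
$I_p$.

The kernels of $k^2\Delta_k^{-1}$ and $k\p_y\Delta_k^{-1}$ are
$O(ke^{-k|y-z|})$, and $|b|\lesssim|y-p|^{n-2}$. Schur's test therefore gives
\[
\sum_{i\le2}k^{2-i}\big\|(|y-p|+1/k)^{2-n}g^{(i)}\big\|\lesssim1 .
\]
For $d\le1/k$ we have $g-\tilde g=\int_p^yk^{-1}\sinh(k(y-z))\,b\zeta\,dz$, and
so $d^{-n}(g-\tilde g)^\sharp\lesssim|\zeta|+d^{-1}|\int_p^y|\zeta|\,dz|$. By the
inequalities of Hardy and Sobolev, \eqref{eq:HS} is replaced by
\[
\|d^{-n}(g-T_pg)^\sharp\|_{L^2(I_p)}\lesssim1,\qquad
|\p_y^iT_pg|\lesssim k^{i+1/2-n}1_{d\le1/k}.
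\]
Furthermore, $\Delta_kT_pg$ is supported where $d\sim1/k$. As in the proof of
\eqref{eq:T1}, the contribution of $g-T_pg$ to \eqref{eq:Gsize} is square
summable. That of $T_pg$ is $O((k\delta_p)^{-n})$ if $k\delta_p>1$, and
$O((k\delta_p)^{n\vt})$ otherwise. This proves \eqref{eq:Gsize}.
\end{proof}

\appendix

\section{Cauchy integrals and boundary evaluations}\label{app:A}

For $\im z\ge0$ we have $\frac1{x-z}=i\int_0^\infty e^{-i\sigma(x-z)}d\sigma$.
For functions on $\R$, this identity and Plancherel's theorem give
\begin{equation}\label{eq:line}
\begin{gathered}
\Big|\int\frac{u\,dx}{x-z}\Big|\le\|\hat u\|_{L^1}
\lesssim\|u\|_{L^2}^{1/2}\|u'\|_{L^2}^{1/2},\\
\int_\R\Big(\Big|\int\frac{u\,dx}{x-z}\Big|^2
+\Big\|\frac u{x-z}\Big\|_{H^{-1}}^2\Big)dz\lesssim\|u\|_{L^2}^2 .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:C}]
We write $\frac1{U-c}=a_0+\frac\eta{U-c}$ and test with $\zeta\in H^1_0$,
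$\|\zeta\|_X\le1$. By \eqref{eq:Sob}, $\|(\rho/d)^{1/4}\zeta/\rho\|\lesssim1$.
Hence the part with $a_0$ is $O(\|M(d/\rho)^{1/4}u\|)$, which suffices for
(1)--(3).

On a layer $J$ we may regard $\rho$, $\nu$ and $M$ as constants. In the variable
$x=U/\nu$, the first bound in \eqref{eq:line} becomes
\begin{equation}\label{eq:layer}
\Big|\int_J\frac{\eta\phi}{U-c}\Big|\lesssim\frac\rho\nu\,
\|\phi\|_{L^2(J)}^{1/2}\,\big\||\phi'|+|\phi|/\rho\big\|_{L^2(J)}^{1/2},
\end{equation}
for $\phi\in H^1(J)$ that vanish at any wall in $J$. Let $\ell=\min(\rho,1/k)$
and $E=\|u\|_{L^2(J)}+\ell\|u'\|_{L^2(J)}$. On $J$ we have
$|u|\lesssim\ell^{-1/2}E$ and $|\zeta|\lesssim\ell^{1/2}$. So $u\zeta$ and
$(u\zeta)'$ have $L^2(J)$ norms $O(\ell^{1/2}E)$ and $O(\ell^{-1/2}E)$. Taking
$\phi=W\mu u\zeta$ in \eqref{eq:layer} proves (1). Taking $\phi=b|u|^2$ and using
$\sup_J|u|^2\lesssim\|u\|_{L^2(J)}\|u\|_X$ proves (4).

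For (2) and (3), put $z=c/\nu$. Then
\[
\int_J\frac{W\mu\eta u\zeta}{U-c}\,dy
=\int\frac{1_Ju}{x-z}\cdot\frac{W\mu\eta\zeta}{|U'|}\,dx .
\]
The second factor has $H^1(dx)$ norm $O(M\rho^{1/2})$, and
$\|1_Ju\|_{L^2(dx)}\sim\rho^{-1/2}\|u\|_{L^2(J)}$. We conclude with the second
bound in \eqref{eq:line}, since $dz\sim dc/\la$ for $J\subset I_P$ and $dz=dc$
for $J\subset I_Q$.
\end{proof}

\begin{lem}\label{lem:wall}
Let $w\in Q$ be a wall and $\chi_w=\chi(2k(y-w)/\epsilon)$. For $\phi\in H^1(I)$
that are smooth near $w$,
\begin{align*}
\Big|\int\frac{\chi_w\phi}{U-c}\Big|&\lesssim
k^{-1/2}\|\phi\|_{1,I_w}+|\log\la|\,|\phi(w)|,\\
|\phi'(w)|&\lesssim\Big|\int\chi_wH_c\phi\Big|
+k^{1/2}\|\phi\|_{1,I_w}+|\log\la|\,|\phi(w)| .
\end{align*}
\end{lem}

\begin{proof}
Apply \eqref{eq:layer} to $\chi_w(\phi-\phi(w))$. In the variable $x=k|U|$, the
remaining integral $\int\chi_w/(U-c)$ is a Cauchy integral over $x>0$ of a
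function with bounded support and bounded $C^1$ norm. It is therefore
$O(1+\log_+\frac1{k\la})$, which proves the first bound. The second follows from
the first by integrating $\int\chi_w\phi''$ by parts.
\end{proof}

\section{The model flow}

\begin{lem}\label{lem:model}
Let $V=\gamma x^n$ with $\gamma\in\R\setminus\{0\}$ and $n\ge2$. Let
$\kappa\ge0$, $|z|=1$ and $\im z\ge0$. Suppose that $\phi\in H^1_{loc}$ solves
\[
-\phi''+\kappa^2\phi+\frac{V''}{V-z}\phi=0
\]
on $\R$, or on a half-line with $\phi(0)=0$, and that
$\langle x\rangle^{-n-1/3}\phi\in L^2$. Then $\phi=0$.
\end{lem}

\begin{proof}
If $\kappa>0$, there is a basis of solutions asymptotic to $e^{\pm\kappa|x|}$ at
each end. If $\kappa=0$, a basis is given by $V-z$ and
$(V-z)\int_x^{\pm\infty}(V-z)^{-2}$. The growth condition excludes the larger
solution, so $\phi=O(|x|^{1-n})$ and $\phi'=O(|x|^{-n})$. Testing with $\phi$
gives
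\[
\int|\phi'|^2+\kappa^2|\phi|^2+\frac{V''}{V-z}|\phi|^2\,dx=0 .
\]
Let $\xi=\phi/(V-z)$. If $\im z>0$, the imaginary part gives $\int V''|\xi|^2=0$.
The real part is then $\int|\phi'|^2+\kappa^2|\phi|^2+VV''|\xi|^2=0$, and
$VV''\ge0$ implies $\phi=0$.

If $z$ is real, the zeros of $V-z$ are simple and $zV''>0$ at each of them. The
imaginary part shows that $\phi$ vanishes there, so $\phi\in H^2_{loc}$ by
Hardy's inequality. An integration by parts gives
$\int(V-z)^2(|\xi'|^2+\kappa^2|\xi|^2)=0$. Since $\phi\in C^1$, it is a constant
multiple of $V-z$, and since it decays, it is zero.
\end{proof}

\end{document}
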